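\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\defeq}{\stackrel{\rm{def}}{=}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Relaxation with a distributed nonlinearity]
{Relaxation of Klein--Gordon fields with a distributed nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Global attraction for the Klein--Gordon equation on the line is known when a
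local nonlinearity acts at finitely many points. We prove it for real fields
with an analytic nonlinearity distributed over an interval, provided that the
interval is short compared with the inverse of the mass. Some restriction of
this kind is necessary. Every finite energy solution converges, uniformly and
in local energy norms, to a single stationary state. Nothing is assumed about
internal modes, threshold resonances, or the Fermi golden rule. The proof
continues non-radiating solutions to complex time and ends with Liouville's
theorem.
\end{abstract}

\maketitle

\section{Introduction}
\label{int}

We consider a real Klein--Gordon field on the line whose self-interaction is
spread over a bounded interval:
\begin{equation}
\label{eq:kg}
\partial_t^2 u-\partial_x^2u+m^2u+f(x,u)\,\mu=0\,,\qquad m>0\,.
\end{equation}
Here $\mu$ is a Borel probability measure on $[0,1]$. The case of main interest
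is $\mu=a(x)\,dx$, but point masses are allowed. The function $f(x,z)$ is Borel
in $x$ and real for real $z$. We assume that for some nondecreasing function
$\Phi$ and some $A\geq1$,
\begin{gather}
\label{eq:h1}
f(x,\cdot)\text{ is holomorphic in }|\Im z|<1\,,\qquad |f(x,z)|\leq\Phi(|z|)\,,\\
\label{eq:h2}
zf(x,z)\geq z^2/A\,,\qquad z\in\RR\,,\quad |z|\geq A\,.
\end{gather}
An example is $f=z^p+\sum_{j<p}a_j(x)z^j$ with $p\geq3$ odd and arbitrary
bounded real $a_j$. The equation is globally well posed in
$\cE\defeq H^1(\RR;\RR)\times L^2(\RR;\RR)$, and we prove

\begin{theorem}
\label{T:main}
There exists $\delta>0$, depending only on $A$ and $\Phi$, with the following
property. Let $0<m\leq\delta$ and let $u$ solve \eqref{eq:kg} with data in
$\cE$. Then there are a stationary solution $S\in H^1(\RR)$ of \eqref{eq:kg}
and a finite energy solution $u_+$ of the free Klein--Gordon equation such that
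$r\defeq u-S-u_+$ satisfies, for every $R$,
\begin{equation}
\label{eq:t1}
\|\partial_xr(t)\|_{L^2(\RR)}+\|r(t)\|_{L^\infty(\RR)}
+\|\partial_tr(t)\|_{L^2(-R,R)}\longrightarrow0\,,\qquad t\to+\infty\,.
\end{equation}
In particular,
\begin{equation}
\label{eq:t2}
\|u(t)-S\|_{L^\infty(\RR)}+\|u(t)-S\|_{H^1(-R,R)}
+\|\partial_tu(t)\|_{L^2(-R,R)}\longrightarrow0\,.
\end{equation}
\end{theorem}

The constant $\delta$ depends neither on the energy nor on $\mu$. Because of
this uniformity we can also fix the mass and the nonlinearity, and let the
width of the interaction region be the small parameter.

\begin{theorem}
\label{T:thin}
Let $m>0$, and let $P$ be a real polynomial of odd degree $p\geq3$ with leading
coefficient $c_p>0$. There exists $\ell=\ell(m,P)>0$ such that, for every
probability measure $\mu$ on $[0,\ell]$, the conclusions of Theorem
\ref{T:main} hold for all real finite energy solutions of
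\begin{equation}
\label{eq:thin}
\partial_t^2u-\partial_x^2u+m^2u+P(u)\,\mu=0\,.
\end{equation}
\end{theorem}

To deduce this from Theorem \ref{T:main}, put
$u(x,t)=\lambda\tilde u(x/\ell,t/\ell)$ with $\lambda=(c_p\ell)^{-1/(p-1)}$.
Then $\tilde u$ solves \eqref{eq:kg} with mass $\ell m$ and with
$f(z)=\ell\lambda^{-1}P(\lambda z)$. This polynomial is monic and its other
coefficients tend to $0$ with $\ell$. Hence \eqref{eq:h1} and \eqref{eq:h2}
hold for small $\ell$ with $A=2$ and $\Phi(s)=2(1+s)^p$.

The rest of the introduction describes earlier work, gives two examples which
explain the hypotheses, and outlines the proof.

\subsection{Motivation}

Komech has conjectured that finite energy solutions of generic Hamiltonian wave
equations converge locally to stationary states, or to stationary orbits when
there is a continuous symmetry -- see the survey \cite{KoKo}. For $m=0$ he
proved this on the line for a nonlinearity distributed over a bounded interval
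\cite{Ko}. There every nonzero frequency propagates, so any motion at the ends
of the interval costs energy.

A positive mass opens the gap $(-m,m)$, in which oscillations can be trapped.
They can lose energy only by generating harmonics outside the gap. Near an
equilibrium this mechanism was analysed by Soffer--Weinstein \cite{SW} and
Bambusi--Cuccagna \cite{BC}, under a nonvanishing condition known as the Fermi
golden rule. See Lei--Liu--Yang \cite{LLY} and
Chen--Diebou--Kairzhan--Pusateri \cite{CDKP} for recent work on internal modes.

For data of arbitrary size the basic results are due to Komech--Komech. They
proved attraction to solitary waves for a complex field coupled to one
$U(1)$-invariant polynomial oscillator \cite{KK1}, to finitely many \cite{KK2},
and to a rank one mean field \cite{KK3}. Their method has two steps. Limit
trajectories are shown to have compact time spectrum, and the Titchmarsh
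convolution theorem then reduces the spectrum to a point. Comech \cite{Co}
extended the second step to distributed nonlinearities. The first step, however,
uses that there are only finitely many oscillators, since each of them
multiplies the bound on the spectrum by its degree. For $N$ cubic oscillators
the hypothesis of \cite{KK2} requires spacings of size $\cO(3^{-N/2}/m)$, and no
continuum limit can be taken.

As far as we know, the literature contains no such attraction theorem for
$m>0$ and a local nonlinearity acting on an interval. Theorem \ref{T:main}
extends the conclusion of \cite{Ko}, for analytic scalar nonlinearities, to
small positive masses. Theorem \ref{T:thin} shows that, for real fields, the
attraction found in \cite{KK1} persists when the oscillator is smeared out. It
also covers any number of oscillators in a fixed interval.

We do not treat the $U(1)$-invariant complex equation. In complex time
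$|\psi|^2$ becomes $\psi(t)\overline{\psi(\bar t)}$, which does not control its
factors, and our argument breaks down. We also do not claim that $r(t)\to0$ in
$L^2(\RR)$, and our $\delta$ is not explicit.

\subsection{The r\^oles of the nonlinearity and of the mass}
\label{ex}

A small mass does not rule out trapped linear oscillations. Take
$P(z)=z^3-\alpha z$, $0<\alpha<2m$, in Theorem \ref{T:thin}. For small $\ell$
the operator $-\partial_x^2+m^2-\alpha\mu$ has an eigenvalue $\omega^2$ close to
$m^2-\alpha^2/4$. The equation linearized at $0$ therefore has localized
periodic solutions, and the decay in \eqref{eq:t2} is a nonlinear effect. When
$\alpha$ is close to $2m$, the first harmonic of $\omega$ outside the gap has
arbitrarily high order.

The bound on the mass cannot be dropped, as the following example of the type
found in \cite{KK2} shows. Let $m>\pi/\sqrt8$, so that
$\omega\defeq\frac13(m^2+\pi^2)^{1/2}<m$, and put $\beta=(m^2-\omega^2)^{1/2}$.
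Computing the jumps of $\partial_xu$ at $0$ and $1$ we find that
\[
u=\frac{e^{-\beta|x|}+e^{-\beta|x-1|}}{1+e^{-\beta}}\cos\omega t
+\frac1{4\pi}\mathbf 1_{[0,1]}(x)\sin\pi x\,\cos3\omega t
\]
is a finite energy periodic solution of \eqref{eq:kg} with
\[
\mu=\tfrac12(\delta_0+\delta_1)\,,\qquad f(z)=2(z^3-\alpha z)\,,\qquad
\alpha=\frac34+\frac{2\beta}{1+e^{-\beta}}\,.
\]

\subsection{Method of proof and organization of the paper}

In \S\ref{pr} we show that if $U$ is a limit of time translates of $u$, then
$w(t)=U(0,t)$ has spectrum in $[-m,m]$. This step is taken from
\cite{KK1,KK2}. Thus $w$ is an entire function, and by Bernstein's inequality
it varies slowly along each horizontal line.

We make no attempt to bound the spectrum inside the interval. Instead we solve
the equation from $x=0$ to $x=1$, with $x$ as the evolution variable. In
\S\ref{npt} we set up this problem and prove a bound on $U$ which is independent
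of the energy. Since the data vary slowly, $U(\cdot,t)$ is close to the static
massless solution which enters the interval with value $w(t)$ and slope $0$. If
$G(w(t))$ is the slope with which that solution leaves, matching at $x=1$ gives
\[
G(w(t))=\cO(m)\,.
\]

For real $t$ this says only that $U$ is nearly stationary. But the relation
persists for complex $t$, as long as $w(t)$ stays in a fixed disc centered at
$w(0)$. In \S\ref{mc} we find a circle in that disc on which $|G|$ is bounded
from below. The entire function $w$ cannot cross this circle, so it is
constant. This argument is given in \S\ref{spm}, and the free wave $u_+$ is
constructed in Appendix \ref{A}.

Continuation to the complex domain is a familiar way of detecting very weak
radiation, going back in the context of breathers to Segur--Kruskal \cite{SK}.
There one studies the solution near a complex singularity. Here the circle keeps
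us away from all singularities.

\section{Preliminaries}
\label{pr}

This section collects facts which hold for every $m>0$.

\subsection{Well posedness in the energy space}

Put $\la k\ra=(k^2+m^2)^{1/2}$. To a real function $v(x,t)$ we associate the
profile
\begin{equation}
\label{eq:prof}
a(k,t)\defeq e^{-it\la k\ra}\big(\partial_t\hat v+i\la k\ra\hat v\big)\,,\qquad
\|a(t)\|_{L^2}^2=\int(v_t^2+v_x^2+m^2v^2)\,dx\,,
\end{equation}
where $\hat v$ is the unitary Fourier transform in $x$. The equation
\begin{equation}
\label{eq:lin}
\partial_t^2v-\partial_x^2v+m^2v+g(x,t)\,\mu=0
\end{equation}
says that $a(t)-a(s)=b_{[s,t]}$, where
\[
b_I(k)\defeq-\frac1{\sqrt{2\pi}}\int_I\int e^{-it\la k\ra-iky}g(y,t)\,d\mu(y)\,dt\,.
\]
For $|I|\leq1$ we have
\begin{equation}
\label{eq:bI}
\|b_I\|_{L^2}\leq C_m|I|^{1/2}\sup_{[0,1]\times I}|g|\,.
\end{equation}
On $|k|\leq1$ this is clear. On $\pm k\geq1$ it follows from Minkowski's
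inequality in $y$, the substitution $\omega=\la k\ra$, and Plancherel's theorem
in $t$.

Since $H^1\subset L^\infty$, \eqref{eq:bI} and the contraction principle give
unique local solutions of \eqref{eq:kg} in $C([0,T];\cE)$. They conserve
\[
\frac12\int(u_t^2+u_x^2+m^2u^2)\,dx+\int F(x,u)\,d\mu\,,\qquad
F(x,z)=\int_0^zf(x,\zeta)\,d\zeta\,.
\]
To justify this, replace the nonlinear term by $M_\epsilon(f(x,M_\epsilon u)\mu)$,
where $M_\epsilon$ is an even mollifier. The new equation conserves the energy
with $F(x,M_\epsilon u)$, and its solutions converge in $C([0,T];\cE)$ because
the contraction is uniform in $\epsilon$. By \eqref{eq:h2}, $F\geq-A\Phi(A)$.
Hence solutions are global and bounded in $\cE$.

\subsection{Functions with spectrum in the gap}

Let $\cB$ be the space of bounded continuous functions on $\RR$ whose Fourier
transform is supported in $[-m,m]$. It contains the constants. Every $w\in\cB$
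extends to an entire function, and $w(\cdot+i\sigma)\in\cB$ for real $\sigma$.
With $\|w\|_\sigma\defeq\sup_{\Im t=\sigma}|w(t)|$ we have Bernstein's inequality
\cite[Chapter 11]{Bo} and its consequence by Taylor's formula:
\begin{equation}
\label{eq:bern}
\|w'\|_\sigma\leq m\|w\|_\sigma\,,\qquad
\|w\|_{\sigma+\tau}\leq e^{m|\tau|}\|w\|_\sigma\,.
\end{equation}

For $\Re s>0$ let $\kappa(s)=(s^2+m^2)^{1/2}$, with $\Re\kappa>0$. A classical
Laplace transform formula for the Bessel function $J_1$ reads
\begin{equation}
\label{eq:K}
\kappa(s)=s+\int_0^\infty e^{-st}K(t)\,dt\,,\qquad K(t)\defeq\frac{mJ_1(mt)}t\,.
\end{equation}
We write $K*w(t)=\int_0^\infty K(\tau)w(t-\tau)\,d\tau$. Since
$J_1(t)/t$ is integrable,
\begin{equation}
\label{eq:K1}
\|K*w\|_\sigma\leq C_0m\|w\|_\sigma\,,\qquad K*1=m\,,
\end{equation}
where $C_0$ is an absolute constant. This bound holds for every $w$ which is
bounded on the line $\Im t=\sigma$.

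\subsection{Limit trajectories}

\begin{definition}
\label{d:nr}
A continuous real distributional solution $U$ of \eqref{eq:kg} on $\RR^2$ is
\emph{non-radiating} if $\sup_t\|U(t)\|_{H^1}<\infty$, if $U(x,\cdot)\in\cB$ for
all $x\notin(0,1)$, and if
\begin{equation}
\label{eq:ext}
U_x=U_t+K*U\ \text{ for }x<0\,,\qquad U_x=-U_t-K*U\ \text{ for }x>1\,.
\end{equation}
\end{definition}

\begin{lemma}
\label{l:lim}
Let $u$ be a solution of \eqref{eq:kg} which is bounded in $\cE$. Every sequence
$t_n\to+\infty$ has a subsequence along which $u(x,t+t_n)$ converges, locally
uniformly in $\RR^2$, to a non-radiating solution.
\end{lemma}

\begin{proof}
The bound in $\cE$ makes $u$ bounded and uniformly continuous. A subsequence
therefore converges to a solution $U$, which is bounded in $H^1$.

For $t\geq0$ let $v$ be the difference of $u$ and the free solution with the
same data, and put $v=0$ for $t<0$. Free finite energy solutions tend to $0$ in
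$L^\infty$, by the dispersive estimate and density. Hence $v(x,t+t_n)\to U$
boundedly and pointwise.

For $\Re s>0$ the Laplace transform $V(\cdot,s)$ of $v$ lies in $H^1$, and
$V_{xx}=\kappa^2V$ for $x>1$. Therefore
\begin{equation}
\label{eq:V}
V(x,s)=e^{-\kappa(s)(x-1)}V(1,s)\,,\qquad x\geq1\,.
\end{equation}
By \eqref{eq:K} this gives $v_x=-v_t-K*v$ for $x>1$, in the sense of
distributions. As $K\in L^1$, the identity passes to $U$.

Next we apply Plancherel's theorem on the line $s=\epsilon+i\omega$:
\[
\int_\RR\frac{|V(1,\epsilon+i\omega)|^2}{2\Re\kappa(\epsilon+i\omega)}\,d\omega
=2\pi\int_0^\infty e^{-2\epsilon t}\|v(t)\|^2_{L^2(1,\infty)}\,dt\leq\frac C\epsilon\,.
\]
Let $I$ be a compact subset of $\{|\omega|>m\}$. The function $\kappa$ continues
analytically across $iI$ and is imaginary there, so
$\Re\kappa(\epsilon+i\omega)\leq C_I\epsilon$ for $\omega\in I$. In view of
\eqref{eq:V}, $V(x,\epsilon+i\,\cdot)$ is bounded in $L^2(I)$ as $\epsilon\to0$,
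for each $x\geq1$.

Now let $\hat\varphi\in C_c^\infty(\{|\omega|>m\})$. By Fatou's lemma,
$\varphi*v(x,\cdot)\in L^2(\RR)$. This function has a bounded derivative, so it
tends to $0$ at infinity. Hence $\varphi*U(x,\cdot)=0$, which means that
$U(x,\cdot)\in\cB$. The region $x\leq0$ is treated in the same way.
\end{proof}

\subsection{Evolution in the space variable}

For a function $U$ of $(y,t)$, $0\leq y\leq1$, we write
\begin{gather*}
N_U(dy,t)\defeq f(y,U(y,t))\,d\mu(y)+m^2U(y,t)\,dy\,,\\
\cT_mU(x,t)\defeq\frac12\int_{-1}^1\int_{[0,x)}(x-y)\,N_U\big(dy,t+\theta(x-y)\big)\,d\theta\,.
\end{gather*}
Thus $\cT_mU$ is the Duhamel term for $\partial_x^2-\partial_t^2$, with $x$ as
the evolution variable. The definition also makes sense for $m=0$.

\begin{lemma}
\label{l:side}
Let $U$ be non-radiating, and put $w=U(0,\cdot)$, $w_1=U(1,\cdot)$. Then on
$[0,1]\times\RR$,
\begin{equation}
\label{eq:side}
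U=W+\cT_mU\,,\qquad W(x,t)\defeq w(t+x)+\frac12\int_{-x}^xK*w(t+\tau)\,d\tau\,,
\end{equation}
and for all $t\in\RR$,
\begin{equation}
\label{eq:match}
\int_{[0,1]}N_U(dy,t-y)=-2w'(t)-K*w(t)-K*w_1(t-1)\,.
\end{equation}
\end{lemma}

\begin{proof}
On $\cB$ differentiation is convolution with a Schwartz function. Together with
\eqref{eq:ext} this shows that $U$ is $C^1$ up to the boundary in each of the
regions $x\leq0$ and $x\geq1$. We apply d'Alembert's formula with Cauchy data on
$x=-\epsilon$, and let $\epsilon\to0$. The limiting data are $w$ and $w'+K*w$,
and we obtain \eqref{eq:side}.

Next, $(\partial_x-\partial_t)(U_x+U_t)=m^2U+f(x,U)\mu$. We integrate this along
the line $y\mapsto(y,t-y)$ from $y=-\epsilon$ to $y=1+\epsilon$. By
\eqref{eq:ext}, $U_x+U_t$ equals $2w'+K*w$ at $x=0-$ and $-K*w_1$ at $x=1+$.
This gives \eqref{eq:match}. Both computations are justified by first
mollifying $U$ and the source.
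\end{proof}

The function $W$ is entire in $t$. By \eqref{eq:bern} and \eqref{eq:K1},
\begin{equation}
\label{eq:W}
|W(x,t+\tau)-w(t)|\leq Cm\|w\|_{\Im t}\,,\qquad t\in\CC\,,\quad-2\leq\tau\leq2\,,
\end{equation}
with an absolute constant $C$.

\section{Nonlinear perturbation theory}
\label{npt}

In \S\S\ref{npt}--\ref{spm} we assume that $m\leq1$. All constants, including
those implicit in $\cO(\cdot)$ and in the words ``$m$ small'', depend only on $A$
and $\Phi$. Put
\[
B\defeq2A+1\,,\qquad \Omega\defeq\{z:|\Re z|\leq B+2\,,\ |\Im z|\leq\tfrac12\}\,.
\]
By Cauchy's estimates, $f(x,\cdot)$ has Lipschitz constant $L=4\Phi(B+3)$ on
$\Omega$. For $\sigma\geq0$ and $t_0\in\CC$ let
\[
\Sigma_\sigma\defeq\{t:|\Im t|\leq\sigma\}\,,\qquad
\Delta(t_0)\defeq\{(x,t_0+\tau):0\leq x\leq1\,,\ x-2\leq\tau\leq2-x\}\,.
\]
We denote by $D$ any of the sets $[0,1]\times\Sigma_\sigma$ and $\Delta(t_0)$,
or the part of such a set where $x\leq x_1$. The operator $\cT_m$ acts on
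continuous functions $D\to\Omega$.

\begin{lemma}[Stability]
\label{l:stab}
There are $C_1,\eta_0>0$ with the following properties.

\noindent
{\rm(a)} Let $U,\tilde U:D\to\Omega$ be continuous solutions of $U=W+\cT_mU$ and
$\tilde U=\tilde W+\cT_{\tilde m}\tilde U$, where $0\leq\tilde m\leq m$. Then
\[
\sup_D|U-\tilde U|\leq C_1\big(\sup_D|W-\tilde W|+m^2-\tilde m^2\big)\,.
\]

\noindent
{\rm(b)} Let $m\geq0$, let $W$ be continuous on $D$, and let
$S_0:[0,1]\to[-B-1,B+1]$ be continuous. If
$\sup_D|W+\cT_mS_0-S_0|\leq\eta_0$, then $U=W+\cT_mU$ has a continuous solution
with $|U-S_0|\leq\frac12$. If $W$ is real, or independent of $t$, or holomorphic
in $t$ or in a parameter, then so is $U$.
\end{lemma}

\begin{proof}
Let $\nu=L\mu+dy$. For $U,\tilde U:D\to\Omega$ put
$d(x)=\sup_t|U-\tilde U|(x,t)$. Then
\[
|\cT_mU-\cT_m\tilde U|(x,t)\leq\int_{[0,x)}d(y)\,d\nu(y)\,,\qquad
|\cT_m\tilde U-\cT_{\tilde m}\tilde U|\leq(B+3)(m^2-\tilde m^2)\,.
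\]
The $n$th iterate of the first inequality involves an integral over
$y_1<\dots<y_n$. By symmetry this set has $\nu^{\otimes n}$-measure at most
$(L+1)^n/n!$, whether or not $\nu$ has atoms. Iteration gives (a) with
$C_1=(B+3)e^{L+1}$.

For (b) take $\eta_0=\frac12e^{-L-1}$, and define $U_0=S_0$,
$U_{n+1}=W+\cT_mU_n$. By induction $|U_{n+1}-U_n|\leq\eta_0(L+1)^n/n!$, and the
iterates stay within $\frac12$ of $S_0$, hence in $\Omega$. They converge
uniformly, and they inherit the listed properties of $W$.
\end{proof}

The next result is the reason why $\delta$ does not depend on the energy. It
uses \eqref{eq:h2} and the positivity of the kernel of $\cT_m$.

\begin{proposition}[Universal bound]
\label{p:bound}
If $m$ is small, then every non-radiating solution satisfies
\begin{equation}
\label{eq:bound}
|U(x,t)|\leq B\,,\qquad|U(x,t+\tau)-U(x,t)|\leq Cm\,,
\end{equation}
for $0\leq x\leq1$, $t\in\RR$, and $-1\leq\tau\leq1$.
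\end{proposition}

\begin{proof}
The hypotheses and Definition \ref{d:nr} are invariant under $x\mapsto1-x$ and
under $U\mapsto-U$, with the corresponding changes of $f$ and $\mu$.

We first show that $M\defeq\max(\|w\|_0,\|w_1\|_0)\leq2A$. Suppose that $M>2A$.
By symmetry we may assume that $w(t_0)\geq3M/4$ for some $t_0\in\RR$. For small
$m$, \eqref{eq:W} gives $W\geq M/2$ on $\Delta(t_0)$.

If $U\geq A$ on $\Delta(t_0)\cap\{x\leq x'\}$, then $\cT_mU\geq0$ on that set,
and so $U\geq M/2>A$ there. Since $U=W$ at $x=0$, continuity in $x'$ shows that
$U\geq M/2$ on all of $\Delta(t_0)$. This set contains the segment
$\{(y,t_0-y):0\leq y\leq1\}$. By \eqref{eq:h2} the left side of \eqref{eq:match}
at $t_0$ is at least $M/(2A)$. The right side is at most $(2+2C_0)mM$. This is a
contradiction for small $m$.

We turn to the interior. The $H^1$ bound makes
$x\mapsto\|U(x,\cdot)\|_{L^\infty}$ continuous. Suppose that this function takes
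the value $B$, and let $x_1\in(0,1)$ be the first point where it does. We apply
Lemma \ref{l:stab}(a) on $[0,x_1]\times\RR$ to $U$ and its time translates. By
\eqref{eq:W} we obtain the second estimate in \eqref{eq:bound} for $x\leq x_1$.

Changing the sign of $U$ if necessary, choose $t_1$ with
$U(x_1,t_1)\geq B-\frac14$, and put
\[
Z(x)\defeq w(t_1)+\int_{[0,x_1)}(x-y)_+\,N_U(dy,t_1)\,,\qquad0\leq x\leq1\,.
\]
In \eqref{eq:side} we freeze the time in $W$ and in the sources with $y<x_1$.
For $|t-t_1|\leq1-x$ this gives
\begin{equation}
\label{eq:Z}
U(x,t)=Z(x)+\cO(m)+\frac12\int_{-1}^1\int_{[x_1,x)}(x-y)\,
N_U\big(dy,t+\theta(x-y)\big)\,d\theta\,,
\end{equation}
where the last term is absent for $x\leq x_1$. We take $m$ so small that the
error is at most $\frac14$.

Then $Z(0)\leq2A$ and $Z(x_1)\geq2A+\frac12$. Let $x_0$ be the last point before
$x_1$ at which $Z=2A$. On $(x_0,x_1)$ we have $U(\cdot,t_1)\geq2A-\frac14>A$.
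Hence $Z$ is convex on $[x_0,1]$. As $Z(x_1)>Z(x_0)$, it follows that
$Z\geq2A+\frac12$ on $[x_1,1]$.

The last term in \eqref{eq:Z} is nonnegative as long as $U\geq A$. The
continuity argument used above therefore gives $U\geq2A+\frac14$ on the triangle
$x_1\leq x\leq1$, $|t-t_1|\leq1-x$. At its vertex we obtain $w_1(t_1)>2A$, which
contradicts $M\leq2A$.

Thus $|U|\leq B$ on $[0,1]\times\RR$, and Lemma \ref{l:stab}(a) now gives the
second estimate in \eqref{eq:bound} on the whole interval.
\end{proof}

\section{The massless case}
\label{mc}

In this section we study the static equation with $m=0$.

\subsection{The shooting function}

For a constant $z$, the $t$-independent solutions of $S=z+\cT_0S$ are the
solutions of
\begin{equation}
\label{eq:S}
S(x)=z+\int_{[0,1]}(x-y)_+f(y,S(y))\,d\mu(y)\,.
\end{equation}
This formula defines $S$ on all of $\RR$. We have $S''=f(x,S)\mu$, and $S=z$ for
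$x\leq0$. For $x>1$ the function $S$ is affine, with slope
\[
G(z)\defeq\int f(y,S(y))\,d\mu(y)\,.
\]

We call $z_0\in\RR$ \emph{admissible} if \eqref{eq:S} with $z=z_0$ has a real
solution satisfying $|S|\leq B+1$ on $[0,1]$. In particular $|z_0|\leq B+1$. Put
\[
\rho\defeq\eta_0/4\,.
\]
If $z_0$ is admissible, Lemma \ref{l:stab}(b) provides solutions
$S(\cdot\,;z):[0,1]\to\Omega$ for $|z-z_0|\leq3\rho$. They are holomorphic in
$z$ and real for real $z$. Hence $G$ is holomorphic in this disc, and
$|G|\leq\Phi(B+2)$ there. By Lemma \ref{l:stab}(a), the functions obtained from
different admissible points agree wherever both are defined.

\begin{lemma}
\label{l:adm}
Let $z_0$ be admissible, and let $z$ be real with $|z-z_0|\leq3\rho$. If
$|G(z)|<1$, then $z$ is admissible.
\end{lemma}

\begin{proof}
We show that $S=S(\cdot\,;z)$ satisfies $|S|\leq A+1$ on $[0,1]$. By symmetry it
is enough to exclude $S(x_1)>A+1$ with $x_1\in[0,1]$. Let $(x_-,x_+)$ be the
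component of $\{x\in\RR:S(x)>A\}$ which contains $x_1$. By \eqref{eq:h2}, $S$ is
convex on it.

If $x_-=-\infty$, then $S$ is nondecreasing on this component, because it is
constant near $-\infty$. So $S>A$ everywhere, and \eqref{eq:h2} gives
$G(z)\geq1$.

If $x_-$ is finite, then $x_-\geq0$ and $S(x_-)=A$. By convexity the slope of
$S$ exceeds $1$ on $(x_1,x_+)$. So $x_+=+\infty$ and $G(z)>1$.
\end{proof}

\subsection{A circle without zeros}

\begin{proposition}
\label{p:circle}
There exists $c>0$, depending only on $A$ and $\Phi$, such that for every
admissible $z_0$ there is a radius $\rho_0\in(0,\rho]$ with
\[
|G(z)|\geq c\qquad\text{for}\qquad|z-z_0|=\rho_0\,.
\]
\end{proposition}

\begin{proof}
Otherwise there are measures $\mu_n$, functions $f_n$ satisfying \eqref{eq:h1}
and \eqref{eq:h2}, and admissible points $z_n$, for which
\[
\sup_{0<s\leq\rho}\ \min_{|\zeta|=s}|G_n(z_n+\zeta)|\longrightarrow0\,.
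\]
By Montel's theorem we may assume that $G_n(z_n+\zeta)$ converges locally
uniformly in $|\zeta|<3\rho$. The limit has a zero on every circle $|\zeta|=s$
with $0<s\leq\rho$, so it vanishes identically.

In particular $G_n(z_n+\rho)\to0$. By Lemma \ref{l:adm}, $z_n+\rho$ is
admissible for large $n$. The functions $G_n(z_n+\rho+\zeta)$ are then
holomorphic and uniformly bounded in $|\zeta|<3\rho$, and they tend to $0$ near
$\zeta=0$. By Vitali's theorem they tend to $0$ locally uniformly in the whole
disc.

Repeating this step, we find that for each fixed $j$ the point $z_n+j\rho$ is
admissible for large $n$. This is impossible when $j\rho>2(B+1)$.
\end{proof}

\section{Small positive mass}
\label{spm}

We now combine the preceding sections to identify the non-radiating solutions,
and then prove Theorem \ref{T:main}.

\subsection{Continuation to complex time}

\begin{theorem}
\label{T:rig}
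If $m$ is small, then every non-radiating solution is independent of $t$.
\end{theorem}

\begin{proof}
Let $U$ be non-radiating, and put $z_0=w(0)$. By \eqref{eq:side},
\eqref{eq:W} and \eqref{eq:bound}, the function $S_0=U(\cdot,0)$ satisfies
\[
|S_0|\leq B\,,\qquad z_0+\cT_0S_0-S_0=\cO(m)\,.
\]
Lemma \ref{l:stab}(b) shows that $z_0$ is admissible. Let $\rho_0\leq\rho$ be
given by Proposition \ref{p:circle}.

We begin with an estimate on one horizontal line $\Im t=\sigma$. Suppose that
$\|w\|_\sigma\leq B+1$. Suppose also that \eqref{eq:side} and \eqref{eq:match}
hold on this line for a continuous $\Omega$-valued function $U$, with
$w_1=U(1,\cdot)$. We claim that for $t$ on the line,
\begin{equation}
\label{eq:key}
|w(t)-z_0|\leq2\rho\quad\Longrightarrow\quad|G(w(t))|\leq C_2m\,.
\end{equation}
Indeed, \eqref{eq:W} gives $W=w(t)+\cO(m)$ on $\Delta(t)$. Lemma
\ref{l:stab}(a), with $\tilde W\equiv w(t)$ and $\tilde m=0$, then gives
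\[
U=S(\cdot\,;w(t))+\cO(m)\qquad\text{on }\Delta(t)\,.
\]
Hence the left side of \eqref{eq:match} is $G(w(t))+\cO(m)$. The right side is
$\cO(m)$ by \eqref{eq:bern} and \eqref{eq:K1}. This proves \eqref{eq:key}, with
$C_2$ independent of $\sigma$.

From now on we assume that $C_2m<c$. Then on every such line $w$ omits the
circle $|z-z_0|=\rho_0$.

By Proposition \ref{p:bound} this applies to the real line. Since $w(0)=z_0$ and
$w$ is continuous, the statement
\begin{equation}
\label{eq:ind}
|w(t)-z_0|<\rho_0\qquad\text{for all }t\in\Sigma_\sigma
\end{equation}
holds for $\sigma=0$. We will show that if it holds for some $\sigma\geq0$, then
it holds for $\sigma'=\sigma+m^{-1}\log2$.

The second inequality in \eqref{eq:bern}, applied to $w-z_0\in\cB$, gives
\[
|w-z_0|\leq2\rho\qquad\text{on }\Sigma_{\sigma'}\,.
\]
In particular $|w|\leq B+1$ there. With $S_0=S(\cdot\,;z_0)$ we obtain from
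\eqref{eq:W} that, for small $m$,
\[
|W+\cT_mS_0-S_0|\leq|W-z_0|+m^2(B+1)\leq2\rho+\cO(m)\leq\eta_0
\]
on $[0,1]\times\Sigma_{\sigma'}$. By Lemma \ref{l:stab}(b), \eqref{eq:side} has
a continuous $\Omega$-valued solution on this set, holomorphic in $t$ in the
interior of the strip. By Lemma \ref{l:stab}(a) it coincides with $U$ for real
$t$, and we denote it by $U$ as well.

Both sides of \eqref{eq:match} are now continuous on $\Sigma_{\sigma'}$ and
holomorphic inside. They agree on $\RR$, hence on the whole strip. So
\eqref{eq:key} holds on every horizontal line in $\Sigma_{\sigma'}$. The
connected set $w(\Sigma_{\sigma'})$ contains $z_0$ and omits the circle, which
proves \eqref{eq:ind} for $\sigma'$.

By induction the entire function $w$ is bounded, and by Liouville's theorem it
is constant. Then $W$ does not depend on $t$, and Lemma \ref{l:stab}(a) gives
$U(x,t+\tau)=U(x,t)$ for $0\leq x\leq1$ and all real $\tau$. Consequently
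$U(x,t+\tau)-U(x,t)$ is a bounded solution of the free Klein--Gordon equation on
$\RR^2$ which vanishes for $0\leq x\leq1$. By uniqueness for the Cauchy problem
in the $x$ direction, it vanishes everywhere.
\end{proof}

\subsection{Selection of the limit}

Let $S$ be a stationary non-radiating solution with $S(0)=z$. Since $K*1=m$,
Lemma \ref{l:side} becomes
\begin{equation}
\label{eq:stat}
S=z(1+mx)+\cT_mS\,,\qquad\int_{[0,1]}N_S(dy)+mz+mS(1)=0\,.
\end{equation}
For small $m$ the number $z$ determines $S$. On $[0,1]$ this follows from
Proposition \ref{p:bound} and Lemma \ref{l:stab}(a), and outside $[0,1]$ from
\eqref{eq:ext}.

\begin{lemma}
\label{l:disc}
If $m$ is small, the values $S(0)$ of the stationary non-radiating solutions
form a set all of whose points are isolated.
\end{lemma}

\begin{proof}
Let $z_0$ be such a value. We saw in the proof of Theorem \ref{T:rig} that it is
admissible. For $|z-z_0|\leq2\rho$, Lemma \ref{l:stab}(b) gives an
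$\Omega$-valued solution of the first equation in \eqref{eq:stat}, holomorphic
in $z$. We insert it into the left side of the second equation and call the
result $G_m(z)$.

By Lemma \ref{l:stab}(a), $G_m=G+\cO(m)$. Hence for small $m$ the holomorphic
function $G_m$ does not vanish on the circle of Proposition \ref{p:circle}, and
its zeros are isolated. By uniqueness, every value $S(0)$ near $z_0$ is one of
these zeros.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

We choose $\delta$ so that all the smallness conditions above hold for
$m\leq\delta$. By Lemma \ref{l:lim} and Theorem \ref{T:rig}, every sequence
$t_n\to+\infty$ has a subsequence along which $u(\cdot,t_n)$ converges locally
uniformly to a stationary non-radiating solution.

The limit points of the bounded continuous function $u(0,t)$, as $t\to+\infty$,
form an interval. By Lemma \ref{l:disc} this interval is a single point. Hence
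all the limits are equal to one stationary solution $S\in H^1$, and $u(t)\to S$
uniformly on $[0,1]$.

The function $v=u-S$ is bounded in $\cE$ and solves \eqref{eq:lin} with
\[
g=f(x,u)-f(x,S)\,,\qquad\sup_{0\leq x\leq1}|g(x,t)|\longrightarrow0\,.
\]
Lemma \ref{l:out} below now gives $u_+$ and \eqref{eq:t1}. Free finite energy
solutions tend to $0$ in $L^\infty$ and in local energy norms, so \eqref{eq:t2}
follows. \qed

\begin{remark}
For fixed $f$ and $\mu$, the sign condition \eqref{eq:h2} can be replaced by
assumptions on the solution. Suppose that $u$ is global and bounded in $\cE$,
and that $|u|\leq B$ on $[0,1]$ for large times, where $B$ is now any given
number. Suppose also that $S''=f(x,S)\mu$ has only finitely many real solutions
with $\sup_\RR|S|\leq B+2$. Then the conclusions of Theorem \ref{T:main} hold
for $m\leq\delta(f,\mu,B)$.

Indeed, we need only consider non-radiating solutions bounded by $B$ on
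$[0,1]$, and for them the second estimate in \eqref{eq:bound} follows from Lemma
\ref{l:stab} alone. In the proof of Proposition \ref{p:circle} we keep $f$ and
$\mu$ fixed and assume that $z_n$ converges. An identically vanishing limit
would give $G=0$ on an interval, and hence a continuum of such solutions.
\end{remark}

\appendix

\section{The outgoing wave}
\label{A}

Here we prove the linear statement used in the last step. No rate of decay of
the source is needed. Constants in this appendix may depend on $m$ and on $v$.

\begin{lemma}
\label{l:out}
Let $v$ solve \eqref{eq:lin} for $t\geq0$ and be bounded in $\cE$. Suppose that
\[
\gamma(T)\defeq\sup\{|g(x,t)|:0\leq x\leq1\,,\ t\geq T\}
\]
is finite for $T\geq0$ and tends to $0$ as $T\to\infty$. Then there is a free
finite energy solution $u_+$ such that $r=v-u_+$ satisfies \eqref{eq:t1}.
\end{lemma}

\begin{proof}
Let $a(t)$ be the profile \eqref{eq:prof}. For
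$\varphi\in C_c^\infty(\RR\setminus\{0\})$, integration by parts in $k$ gives
$\partial_t\int a\bar\varphi\,dk=\cO(t^{-2})$. Since $a(t)$ is bounded in $L^2$,
it has a weak limit $a_+$. Let $u_+$ be the real free solution with profile
$a_+$.

Fix $\epsilon>0$ and an even smooth function $0\leq\chi\leq1$ which vanishes
near $0$ and equals $1$ for $|k|\geq\epsilon$. Write
$(a,b)_\chi=\int\chi a\bar b\,dk$. For $|y|\leq1$ and large $|s|$, the phase
$ky+s\la k\ra$ has derivative at least $c_\chi|s|$ in absolute value on the
support of $\chi$. Each integration by parts gains a factor
$|s|^{-1}\la k\ra^{-1}$. So, in the sense of oscillatory integrals,
\[
\Big|\int\chi(k)e^{iky+is\la k\ra}\,dk\Big|\leq C_\chi|s|^{-3}\,.
\]
Let $I,J\subset[0,\infty)$ be intervals of length at most $1$. Using this bound
when they are far apart, and \eqref{eq:bI} otherwise, we obtain
\[
|(b_I,b_J)_\chi|\leq C_\chi\,(1+\operatorname{dist}(I,J))^{-3}\,
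\gamma(\inf I)\,\gamma(\inf J)\,.
\]
We cut $[0,T]$ and $[T,t]$ into unit intervals, starting from $T$, and sum:
\[
\big|\big(a(T)-a(0),\,a(t)-a(T)\big)_\chi\big|\leq C_\chi\gamma(0)\gamma(T)\,.
\]
Letting $t\to\infty$ we may replace $a(t)$ by $a_+$. Therefore
\[
\int\chi|a_+-a(T)|^2\,dk\leq
\big|\big(a_+-a(0),\,a_+-a(T)\big)_\chi\big|+C_\chi\gamma(0)\gamma(T)\,,
\]
and the right side tends to $0$ as $T\to\infty$, by weak convergence.

Since $r$ is real, it follows that $\la k\ra\hat r$ and $\partial_t\hat r$ tend
to $0$ in $L^2(|k|\geq\epsilon)$. They are also bounded in $L^2(\RR)$. The
frequencies $|k|\leq\epsilon$ thus contribute $\cO(\epsilon)$ to
$\|\partial_xr\|_{L^2}$ and $\cO(\epsilon^{1/2})$ to
$\|\partial_tr\|_{L^2(-R,R)}$. As $\epsilon$ is arbitrary, both norms tend to
$0$. Finally, $\|r\|_{L^\infty}^2\leq2\|r\|_{L^2}\|\partial_xr\|_{L^2}\to0$.
\end{proof}

\end{document}
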